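\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem*{ClaimA}{Claim A}
\newtheorem*{ClaimB}{Claim B}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Real}{Re}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb{CP}^1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}

\begin{document}
\title{Continued fractions of algebraic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

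\begin{abstract}
\noindent
Let $\alpha$ be an irrational algebraic Laurent series over a field of
characteristic zero. We prove that the partial quotients of $\alpha$ have
bounded degrees; in other words, Roth's theorem for algebraic functions
holds with $\varepsilon=0$. The bound is explicit, and it is attained by
functions of every degree. Over $\C$ we also prove that the diagonal Pad\'e
approximants of $\alpha$ have a bounded number of spurious poles. These
results confirm conjectures of Gonchar--Chudnovsky and of Stahl. The same
method removes $\varepsilon$ from Vojta's height inequality for curves over
complex function fields.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent Our subject is the approximation of algebraic functions by
rational ones, and our tools are configuration spaces and braid groups.

\subsection{Partial quotients and spurious poles}
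Let $K$ be a field of characteristic $0$, and let $\alpha\in K((1/t))$ be
algebraic over $K(t)$ but not rational. Then $\alpha$ has an infinite
continued fraction $[b_0;b_1,b_2,\dots]$ whose {\em partial quotients}
$b_k$ are polynomials, non-constant for $k\ge1$. Its convergents $p_k/q_k$
satisfy
\begin{equation}\label{eq: convergents}
\ord_\infty(\alpha-p_k/q_k)=2\deg q_k+\deg b_{k+1}\,,
\end{equation}
where $\ord_\infty$ is the order of vanishing at $t=\infty$.

S.~Uchiyama \cite{Uch} proved the analogue of Roth's theorem: for every
$\varepsilon>0$ and all polynomials $p$ and $q\ne0$,
$$
\ord_\infty(\alpha-p/q)\le(2+\varepsilon)\deg q+C(\alpha,\varepsilon)\,.
$$
Effective versions and extensions are due to D.~and G.~Chudnovsky
\cite{CC}, C.~Osgood \cite{Osg85} and J.~Wang \cite{Wang}. The
{\em $\varepsilon=0$ conjecture}, attributed to A.~Gonchar and the
Chudnovskys (see \cite{AY16}), says that $\varepsilon$ may be dropped.
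Equivalently, the degrees of the $b_k$ should be bounded.

This is known if $\alpha$ satisfies a Riccati equation over $K(t)$, which
covers functions of degree at most $3$ and radicals of rational functions
(see \cite{Kol,Osg73,Sch}). For square roots of polynomials, U.~Zannier
\cite{Zan} showed that the degrees are eventually periodic. Further cases
follow from the asymptotic formulas of A.~Aptekarev and M.~Yattselev
\cite{AY15,AY16,Yat}, which require conditions on the position of the
branch points or on the jump of $\alpha$ across the cuts joining them.
In positive characteristic even Roth's theorem fails \cite{Mah}.

We prove the conjecture in general. Let $F(t,y)=c(t)y^n+\cdots\in K[t,y]$
be the irreducible polynomial with $F(t,\alpha)=0$, and let $D(t)$ be its
discriminant with respect to $y$. Let $\delta$ be the number of distinct
zeros of $cD$ in an algebraic closure of $K$, and set
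$$
\kappa=\kappa(\alpha)=\delta+\deg c-1\,.
$$
If $F$ has degree $m$ in $t$, then $\kappa<2mn$.

\begin{Theorem}\label{Thm: Roth}
For all $p,q\in K[t]$ with $q\ne0$,
$$
\ord_\infty(\alpha-p/q)\le 2\deg q+\kappa\,.
$$
In particular, $\deg b_k\le\kappa$ for every $k\ge1$.
\end{Theorem}

\noindent The bound is attained for every $n\ge2$: the function
$\alpha=(t^n+1)^{1/n}=t+\frac1n t^{1-n}+\cdots$ has
$\kappa=n-1=\deg b_1$. A refinement of the theorem also covers numerators
and denominators of unrelated degrees.

\begin{Corollary}\label{Crl: blocks}
Let $f\in K[[z]]$ be algebraic over $K(z)$ and not rational. There is a
constant $C$ such that
$$
\ord_0(Qf-P)\le\deg P+\deg Q+C
$$
for all non-zero $P,Q\in K[z]$. Thus the blocks in the Pad\'e table of $f$
have bounded size.
\end{Corollary}

\noindent The second main theorem concerns convergence, so let $K=\C$.
Up to adding $b_0$, the convergents are the distinct diagonal Pad\'e
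approximants of $\alpha-b_0$ at infinity. H.~Stahl \cite{Sta97} proved that
they converge to $\alpha$ in capacity in a certain extremal domain
$\Omega\ni\infty$, in which $\alpha$ is single-valued and meromorphic (see
Claim B in Section \ref{ss: Stahl}). Uniform convergence is obstructed by
{\em spurious poles}, that is, poles of the approximants which stay in a
compact part of $\Omega$ and do not correspond to poles of $\alpha$.

Stahl, building on the work of J.~Nuttall \cite{Nut}, conjectured that for
an algebraic function the number of spurious poles is bounded (see
\cite{Sta98,AY16}). This is known for hyperelliptic functions \cite{Sta96}
and for the classes treated in \cite{AY15,Yat}. The next theorem gives it
for every algebraic function. We write $Z(\varphi,E)$ for the number of
zeros of $\varphi$ in $E\setminus\{\infty\}$, counted with multiplicities.

\begin{Theorem}\label{Thm: poles}
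Let $K=\C$ and let $E\subset\Omega$ be compact. For all sufficiently
large $k$,
$$
\deg b_{k+1}+Z(q_k,E)+Z\big(c\,(q_k\alpha-p_k),E\big)\le\kappa\,.
$$
In particular, $p_k/q_k$ has at most $\kappa-1$ poles in
$E\setminus\{\infty\}$.
\end{Theorem}

\noindent V.~Buslaev \cite{Bus} showed that the Baker--Gammel--Wills
conjecture, on locally uniform convergence of a subsequence of the
approximants, fails for a hyperelliptic function. By the following
corollary, for algebraic functions the failure is confined to a bounded
number of points.

\begin{Corollary}\label{Crl: convergence}
Let $K=\C$. Every subsequence of $\{p_k/q_k\}$ has a further subsequence
which converges to $\alpha$ locally uniformly in
$\Omega\setminus(A\cup\{\infty\})$, where $A$ is a set of at most
$\kappa-1$ points.
\end{Corollary}

\noindent The method also gives a Riemann--Hurwitz inequality for moving
targets.

\begin{Theorem}\label{Thm: moving targets}
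Let $X$ be a compact Riemann surface of genus $g$, and let
$f,a_1,\dots,a_r$ be distinct holomorphic maps $X\to\PP$, where $r\ge3$.
Let $S$ be the set of points at which two of these maps take the same
value. Then
$$
(r-2)\Big(\deg f-\sum_{j=1}^r\deg a_j\Big)\le\max\{0,\,2g-2+\#S\}\,.
$$
\end{Theorem}

\begin{Theorem}\label{Thm: Vojta}
Let $\pi\colon\cX\to B$ be a surjective morphism with connected fibres from
a smooth complex projective surface to a smooth projective curve, and let
$\cD\ge0$ be a reduced divisor on $\cX$. There is a constant $C$ with the
following property. If $Y$ is a compact Riemann surface of genus $g$ and
$P\colon Y\to\cX$ is a holomorphic map with $d=\deg(\pi\circ P)>0$ and
$P(Y)\not\subset\cD$, then
$$
\deg P^*(K_{\cX}+\cD)\le 2g-2+\#P^{-1}(\cD)+Cd\,.
$$
\end{Theorem}

\noindent K.~Yamanoi \cite{Yam} proved an inequality of the first kind with
$r-2-\varepsilon$ as the coefficient of $\deg f$ and with an error term
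depending on $\varepsilon$. The second inequality, with a factor
$1+\varepsilon$ on the right and $C$ depending on $\varepsilon$, is Vojta's
conjecture for curves over function fields. P.~Vojta \cite{Voj} obtained
the factor $2+\varepsilon$ for $\cD=0$, and the conjecture was proved by
M.~McQuillan and by Yamanoi (see \cite{Gas}).

\subsection{Plan of the proof of Theorems \ref{Thm: Roth} and
\ref{Thm: poles}}
Our point of view is taken from Y.~Feler \cite{Fel}, who, following V.~Lin,
classified the holomorphic self-maps of configuration spaces of a torus.
He records a map into an ordered configuration space by the differences of
its coordinates, which never vanish and form a simplex of a certain
complex, and he constrains the map through the induced homomorphism to a
braid group. Here the torus is replaced by $\C$, and the source of the map
is a punctured curve.

Let $a_1,\dots,a_n$ be the branches of $\alpha$ and let $R=p/q$. The
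functions
$$
y_j=\frac1{a_j-R}\,,\qquad j=1,\dots,n\,,
$$
form a simplex outside a finite set of punctures. Along a closed curve the
points $0,y_1,\dots,y_n$ trace a braid, whose twist number plays the role
of a winding number. It obeys the argument principle up to an error bounded
by the absolute value of the Euler characteristic, so that each puncture
costs at most $1$.

The twist near infinity is at least $\ord_\infty(\alpha-R)$, and it has to
be balanced by the finite punctures. A pole of $R$ supplies at most its
multiplicity plus $1$; this is the source of the term $2\deg q$. The points
where $R$ meets a branch of $\alpha$ are numerous, but at each of them the
order of the simplex is negative and cancels the cost. The remaining
punctures lie over zeros of $cD$ and account for $\kappa$. To prove Theorem
\ref{Thm: poles}, we replace the neighbourhood of infinity by a large part
of $\Omega$. The poles of $R$ in that part no longer supply the extra $1$,
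so there is room for only a few of them.

The topological ingredients are known. They are the Nielsen--Thurston
action of the braid group on the line \cite{SW}, the twist number studied
by A.~Malyutin \cite{Mal}, and the Milnor--Wood inequality \cite{Mil,Wood}.
Related arguments underlie F.~Bogomolov's proof of the Szpiro inequality and
its hyperelliptic version \cite{ABKP,BKP}. For a smooth fibration with
fibres of genus at least $2$ and $\cD=0$, Theorem \ref{Thm: Vojta} already
follows from the known bound on the self-intersection of a section of a
surface bundle (see \cite{BKM}).

Section \ref{Sec: braids} contains the facts about braids, and Section
\ref{Sec: simplices} the argument principle. Theorems \ref{Thm: Roth} and
\ref{Thm: poles} and their corollaries are proved in Section
\ref{Sec: approximation}, Theorem \ref{Thm: moving targets} in Section
\ref{Sec: targets}, and Theorem \ref{Thm: Vojta} in Section
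\ref{Sec: families}.

\subsection{Notation and definitions}
The order of a meromorphic function $\varphi$ at a point $v$ is written
$\ord_v\varphi$; it is negative at a pole. A constant map to $\PP$ has
degree $0$. Boundaries carry the induced orientation, $\chi$ is the Euler
characteristic, and $\capa$ is the logarithmic capacity.

\begin{Definition}
For $m\ge2$ let
$$
\cE^m=\{(w_1,\dots,w_m)\in\C^m\,|\ w_i\ne w_j\ \text{for}\ i\ne j\}\,,
$$
and let $\cC^m$ be the quotient of $\cE^m$ by permutations of the
coordinates. The {\em braid group} $B_m=\pi_1(\cC^m)$ has the Artin
generators $\sigma_1,\dots,\sigma_{m-1}$. The {\em full twist} $\theta$ is
the central element represented by the loop $s\mapsto e^{2\pi is}w$,
$0\le s\le1$. A braid is {\em split} if, for some $l\in\{1,\dots,m-1\}$,
it lies in the subgroup generated by the $\sigma_i$ with $i\ne l$.
\end{Definition}

\section{Some dynamical properties of braid groups}\label{Sec: braids}

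\noindent This section recalls the twist number and the Milnor--Wood
inequality. Since the exact constants matter later, we include the
arguments.

\subsection{Translation numbers}
Let $\cH$ be the group of increasing homeomorphisms of $\R$ which commute
with $x\mapsto x+1$. The {\em translation number} of $h\in\cH$ is
$\tau(h)=\lim_{k\to\infty}h^k(x)/k$. The limit exists and is independent of
$x$ (see \cite{Ghys}). The following properties come directly from the
definition. The function $\tau$ is invariant under conjugation and monotone
for the pointwise order. For $l\in\Z$ we have $\tau(h^l)=l\tau(h)$ and
$\tau(h+l)=\tau(h)+l$. If $h$ has a fixed point, then $\tau(h)=0$. If
$h(x)\ge x+l$ for some $x\in\R$ and $l\in\Z$, then $\tau(h)\ge l$.

\begin{Lemma}\label{Lm: defect}
For all $h_1,h_2\in\cH$ we have
$|\tau(h_1h_2)-\tau(h_1)-\tau(h_2)|\le1$.
\end{Lemma}

\begin{proof}
Let $l=\lfloor\tau(h_1)\rfloor+1$. Since $\tau(h_1)<l$, we have
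$h_1(x)<x+l$ for all $x$. Hence $h_1h_2\le h_2+l$, and
$$
\tau(h_1h_2)\le\tau(h_2)+l\le\tau(h_1)+\tau(h_2)+1\,.
$$
The same estimate for $h_2^{-1}h_1^{-1}$ gives the lower bound.
\end{proof}

\subsection{The twist number of a braid}
The following statement goes back to Nielsen and Thurston; see \cite{SW}
for the construction of the action.

\begin{ClaimA}
For $m\ge2$ there is a homomorphism $B_m\to\cH$ under which $\theta$
becomes $x\mapsto x+1$ and every split braid has a fixed point.
\end{ClaimA}

\begin{proof}[Explanation]
Identify $B_m$ with the mapping class group of a closed disc $M$ with $m$
punctures, the boundary being fixed pointwise. Give $M$ a complete
hyperbolic metric of finite area with geodesic boundary. The universal
covering of $M$ is a convex subset of the hyperbolic plane, and adding its
limit points makes it a closed disc. Fix a line $\ell$ over $\partial M$.
The complement of the closure of $\ell$ in the boundary of this disc is an
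open interval $I$.

A homeomorphism representing a braid has a unique lift which fixes $\ell$
pointwise. The lift extends to the limit points, and its restriction to $I$
depends only on the braid. This gives an orientation preserving action of
$B_m$ on $I$.

On the limit points, and on the set of lines over $\partial M$, the full
twist acts as a generator of the stabilizer of $\ell$ in the deck group.
Hence it has no fixed point in $I$, and we may identify $I$ with $\R$ so
that $\theta$ becomes $x\mapsto x+1$. As $\theta$ is central, $B_m$ then
acts by elements of $\cH$.

A split braid has a representative which fixes pointwise a chord of $M$
with punctures on both sides. Such a chord is not homotopic into
$\partial M$ with fixed endpoints. Therefore a lift of it which starts on
$\ell$ ends on a different line over $\partial M$. Its endpoint is a fixed
point in $I$.
\end{proof}

\noindent The {\em twist number} $\tau(\beta)$ of $\beta\in B_m$ is the
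translation number of its image in $\cH$. Being invariant under
conjugation, it is defined for free homotopy classes of loops in $\cC^m$,
and hence in $\cE^m$. It changes sign when the loop is reversed.

\begin{Lemma}\label{Lm: separated}
Let $y=(y_1,\dots,y_m)$ be a loop in $\cE^m$, and let $u$ be a loop in
$\C\setminus\{0\}$ with winding number $k$. Suppose that $\{1,\dots,m\}$ is
the disjoint union of non-empty sets $I$ and $J$ such that
$$
\Real\frac{y_i(s)-y_j(s)}{u(s)}>0
\quad\text{for all } i\in I,\ j\in J \text{ and all } s\,.
$$
Then $\tau(y)=k$.
\end{Lemma}

\begin{proof}
Let $w=y/u$. In $(\C\setminus\{0\})\times\cE^m$ the loop $(u,w)$ is
homotopic to the product of $(u,w(0))$ and $(u(0),w)$. Applying the
multiplication map, we see that the braid of $y$ is conjugate to $\theta^k$
times the braid of $w$. Thus $\tau(y)=k+\tau(w)$.

Now subtract from every coordinate of $w$ the continuous function
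$$
\tfrac12\Big(\min_{i\in I}\Real w_i(s)+\max_{j\in J}\Real w_j(s)\Big).
$$
This does not change the free homotopy class of $w$. The points with
indices in $I$ then stay in the right half-plane, and the others stay in
the left half-plane. So the braid of $w$ is conjugate to a split braid, and
$\tau(w)=0$.
\end{proof}

\subsection{The Milnor--Wood inequality}

\begin{Proposition}\label{Prp: MW}
Let $\Sigma$ be a compact connected oriented surface with boundary
components $\Gamma_1,\dots,\Gamma_b$, and let $y\colon\Sigma\to\cE^m$ be
continuous. Then
$$
\Big|\sum_{j=1}^b\tau(y|_{\Gamma_j})\Big|\le\max\{0,-\chi(\Sigma)\}\,.
$$
\end{Proposition}

\begin{proof}
The sum vanishes if $b=0$ or if $\Sigma$ is a disc. Otherwise $g+b\ge2$,
where $g$ is the genus of $\Sigma$. The standard presentation of
$\pi_1(\Sigma)$ gives a relation
$$
[\xi_1,\eta_1]\cdots[\xi_g,\eta_g]\,\beta_1\cdots\beta_b=1
$$
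in $B_m$, where $\beta_j$ represents $y|_{\Gamma_j}$. The product of the
first $g+b-1$ factors is the inverse of the last one. By Lemma
\ref{Lm: defect}, the sum of the twist numbers of all $g+b$ factors is
therefore at most $g+b-2$ in absolute value. A commutator is the product of
$\xi\eta\xi^{-1}$ and $\eta^{-1}$, which have opposite twist numbers, so
$|\tau([\xi,\eta])|\le1$. Hence
$|\sum_j\tau(\beta_j)|\le2g+b-2=-\chi(\Sigma)$.
\end{proof}

\section{Holomorphic maps to ordered configuration spaces}
\label{Sec: simplices}

\noindent We now turn Proposition \ref{Prp: MW} into a statement about
meromorphic functions.

\subsection{Simplices of differences}
The next definition is adapted from \cite{Fel}. The punctured torus used
there is replaced by $\C\setminus\{0\}$, and constant functions are
allowed.

\begin{Definition}
A {\em simplex} on a Riemann surface $U$ is a non-empty collection
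$\Delta=\{y_1,\dots,y_n\}$ of holomorphic functions on $U$ such that
neither the $y_j$ nor the differences $y_i-y_j$, $i\ne j$, vanish anywhere.
We put $y_0=0$, so that $(y_0,y_1,\dots,y_n)$ is a holomorphic map
$U\to\cE^{n+1}$.

For an oriented closed curve $\Gamma$ in $U$, the twist number of its image
is denoted by $\tau(\Delta,\Gamma)$. For a union of such curves we take the
sum. If the $y_j$ are meromorphic at a point or a puncture $v$ of $U$, we
set
$$
\ord_v\Delta=\min_{1\le j\le n}\ord_v y_j
=\min_{0\le i<j\le n}\ord_v(y_i-y_j)\,.
$$
\end{Definition}

\begin{Lemma}\label{Lm: twist of simplex}
Let $\Delta=\{y_1,\dots,y_n\}$ be a simplex on $U$.

$a)$ If the $y_j$ are meromorphic at a puncture $v$ and $\Gamma$ is a small
positively oriented circle around $v$, then
$\tau(\Delta,\Gamma)=\ord_v\Delta$.

$b)$ If $|y_i|>|y_j|$ on a closed curve $\Gamma$ for all $j\ne i$, then
$\tau(\Delta,\Gamma)$ is the winding number of $y_i$ along $\Gamma$.
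\end{Lemma}

\begin{proof}
$a)$ Let $z$ be a local coordinate centred at $v$ and let
$\mu=\ord_v\Delta$. The functions $w_j=z^{-\mu}y_j$, $0\le j\le n$, are
holomorphic at $v$, and their values there are not all equal. Choose
$\zeta\ne0$ such that the numbers $\Real(w_j(v)/\zeta)$ are not all equal.
Let $I$ be the set of indices for which this number is largest, and let $J$
be its complement. If $\Gamma$ is small enough, Lemma \ref{Lm: separated}
applies with $u=\zeta z^\mu$, whose winding number is $\mu$.

$b)$ For $j\ne i$ we have $\Real((y_i-y_j)/y_i)=1-\Real(y_j/y_i)>0$. Apply
Lemma \ref{Lm: separated} with $I=\{i\}$ and $u=y_i$.
\end{proof}

\subsection{An argument principle for simplices}

\begin{Theorem}\label{Thm: argument principle}
Let $V$ be a compact connected Riemann surface with smooth, possibly empty,
boundary, and let $S$ be a finite subset of its interior. Let $\Delta$ be a
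collection of meromorphic functions on $V$ which is a simplex on
$V\setminus S$. Then
$$
\Big|\tau(\Delta,\partial V)-\sum_{v\in S}\ord_v\Delta\Big|
\le\max\{0,-\chi(V\setminus S)\}\,.
$$
\end{Theorem}

\begin{proof}
Remove from $V$ small disjoint open discs centred at the points of $S$. The
remaining surface $\Sigma$ has $\chi(\Sigma)=\chi(V\setminus S)$. Its
boundary consists of $\partial V$ and of negatively oriented circles around
the points $v\in S$. By Lemma \ref{Lm: twist of simplex}$(a)$, these
circles have twist numbers $-\ord_v\Delta$. It remains to apply Proposition
\ref{Prp: MW}.
\end{proof}

\section{Rational approximation of algebraic functions}
\label{Sec: approximation}

\noindent In this section we prove the two main theorems.

We may assume that $K=\C$. Indeed, the coefficients of $\alpha$, $F$, $p$
and $q$ generate a countable field of characteristic $0$, which embeds in
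$\C$. The embedding changes neither $\kappa$, nor the degrees and orders
involved, nor the number of distinct zeros of a polynomial. The only
consequences of our hypotheses that we shall use are that $D\ne0$, that
$F(t,p/q)\ne0$, and that $\alpha$ is not rational. All three are preserved,
the last one because the continued fraction remains infinite. Being
algebraic, the series $\alpha$ converges for large $|t|$.

\subsection{The simplex of an approximation}
Let $X$ be the compact Riemann surface whose function field is the
splitting field of $F$ over $\C(t)$, and let $N$ be the degree of
$t\colon X\to\PP$. Functions of $t$ are also regarded as functions on $X$.
The roots $a_1,\dots,a_n$ of $F$ are meromorphic on $X$. Over the set
$\{t\in\C\,|\ c(t)D(t)\ne0\}$ the covering $t$ is unramified, and the $a_j$
take finite and pairwise distinct values. Each $ca_j$ is a root of a monic
polynomial over $\C[t]$, so it is holomorphic on $t^{-1}(\C)$.

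Fix $R=p/q$ and put
$$
\Delta=\{y_1,\dots,y_n\}\,,\qquad y_j=\frac1{a_j-R}\,.
$$
This is a simplex on the part of $t^{-1}(\C)$ where $cDq\ne0$ and
$a_j\ne R$ for all $j$.

\begin{Definition}
Let $W\subset\C$ be a finite union of disjoint closed Jordan domains with
smooth boundaries. We call $W$ {\em admissible} if $\alpha$ continues to a
single-valued meromorphic function near the closure of $\PP\setminus W$,
and $\partial W$ contains no zero of $cDq$ and no zero of $F(t,R(t))$. We
write $\widetilde W=t^{-1}(W)$, and we denote by $\nu(W)$ the number of
distinct zeros of $cDq$ in $W$.
\end{Definition}

\noindent For an admissible $W$ we have $\nu(W)\ge1$. Otherwise the roots
of $F$ would be single-valued and holomorphic near each component of $W$.
Then $\alpha$ would extend meromorphically to the whole sphere and would be
rational.

\begin{Proposition}\label{Prp: main estimate}
If $W$ is admissible, then
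$$
\tau(\Delta,\partial\widetilde W)\le N\big(Z(cq,W)+\nu(W)-1\big)\,.
$$
\end{Proposition}

\begin{proof}
Let $S'$ be the set of points of $\widetilde W$ lying over zeros of $cDq$.
Let $S''$ be the set of the remaining points of $\widetilde W$ at which
some $a_j-R$ vanishes. The set $S=S'\cup S''$ is finite and lies in the
interior of $\widetilde W$, and $\Delta$ is a simplex on
$\widetilde W\setminus S$.

At a point $v\in S''$ one of the $y_j$ has a pole, so $\ord_v\Delta\le-1$.
At a point $v\in S'$ the function $cq/y_1=q\,ca_1-cp$ is holomorphic, so
$\ord_v\Delta\le\ord_vy_1\le\ord_v(cq)$. Consequently,
\begin{equation}\label{eq: sum of orders}
\sum_{v\in S}\ord_v\Delta\le N\,Z(cq,W)-\#S''\,.
\end{equation}

Let $V$ be a component of $\widetilde W$. It covers a component $W_i$ of
$W$ with some degree $N_V$, and the covering is unramified outside $S'$.
If $W_i$ contains $\nu_i$ distinct zeros of $cDq$, then
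$$
-\chi(V\setminus S)=N_V(\nu_i-1)+\#(S''\cap V)\,.
$$
The degrees $N_V$ over each $W_i$ add up to $N$. Since some $\nu_i$ is
positive, we have $\sum_i\max\{0,\nu_i-1\}\le\nu(W)-1$. Hence
\begin{equation}\label{eq: sum of errors}
\sum_V\max\{0,-\chi(V\setminus S)\}\le N(\nu(W)-1)+\#S''\,.
\end{equation}
By Theorem \ref{Thm: argument principle}, applied to every $V$, the number
$\tau(\Delta,\partial\widetilde W)$ is at most the sum of the left hand
sides of \eqref{eq: sum of orders} and \eqref{eq: sum of errors}. The terms
$\#S''$ cancel.
\end{proof}

\subsection{Proof of Theorem \ref{Thm: Roth}}
Let $W$ be a closed disc centred at $0$, so large that $\alpha$ converges
near and outside its boundary and all finite zeros of $cDq$ and of
$F(t,R(t))$ lie in its interior. Then $W$ is admissible. The complement of
$\widetilde W$ is a union of discs, one around each point
$v\in t^{-1}(\infty)$, and $\Delta$ is a simplex on the punctured discs.
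The curves of $\partial\widetilde W$ go around these points in the negative
direction. By Lemma \ref{Lm: twist of simplex}$(a)$,
$$
\tau(\Delta,\partial\widetilde W)=-\sum_{v\in t^{-1}(\infty)}\ord_v\Delta
=\sum_{v\in t^{-1}(\infty)}\max_j\ord_v(a_j-R)\,.
$$
Near $v$ the function $\alpha\circ t$ is a root of $F$, so it coincides
with one of the $a_j$. The term at $v$ is therefore at least
$e_v\ord_\infty(\alpha-R)$, where $e_v$ is the ramification index of $t$.
Since $\sum e_v=N$, Proposition \ref{Prp: main estimate} gives
\begin{equation}\label{eq: refined}
\ord_\infty(\alpha-p/q)\le\deg c+\deg q+\nu-1\,,
\end{equation}
where $\nu$ is the number of distinct zeros of $cDq$. As
$\nu\le\delta+\deg q$, this proves the inequality of the theorem. The bound
for the partial quotients follows from \eqref{eq: convergents}.
\hfill$\square$

\begin{proof}[Proof of Corollary \ref{Crl: blocks}]
Let $m=\max\{\deg P,\deg Q\}$, and put
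$$
\alpha(t)=f(1/t)\,,\qquad p=t^mP(1/t)\,,\qquad q=t^mQ(1/t)\,.
$$
Then $\deg q=m-\ord_0Q$, and $q$ has at most $\deg Q+1$ distinct zeros.
By \eqref{eq: refined},
$$
\ord_0(Qf-P)=\ord_0Q+\ord_\infty(\alpha-p/q)\le m+\deg Q+\kappa(\alpha)+1\,.
$$
This settles the case $\deg P\ge\deg Q$. The computation is equally valid
for Laurent series. If $\deg P<\deg Q$, apply it to $1/f$ with $P$ and $Q$
interchanged, and use $\ord_0(Qf-P)=\ord_0f+\ord_0(P/f-Q)$.
\end{proof}

\subsection{Stahl's domain}\label{ss: Stahl}
Write $R_k=p_k/q_k$. The diagonal Pad\'e approximant of order $j$ to
$\alpha-b_0$ at infinity equals $R_k-b_0$ for
$\deg q_k\le j<\deg q_{k+1}$ (see \cite{NS}, Chapter 2). For algebraic
functions, Stahl's convergence theorem \cite{Sta97} therefore gives the
following.

\begin{ClaimB}
Among the domains in $\PP$ which contain $\infty$ and to which $\alpha$
continues as a single-valued meromorphic function, there is a largest one,
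$\Omega$, whose complement has the least possible capacity. If
$L\subset\Omega\setminus\{\infty\}$ is compact and contains no pole of
$\alpha$, then for every $\eta>0$
$$
\capa\{t\in L\,:\ |\alpha(t)-R_k(t)|\ge\eta\}\to0
\qquad\text{as } k\to\infty\,.
$$
\end{ClaimB}

\noindent Denote the set in braces by $L_k(\eta)$. It is compact and
includes the poles of $R_k$ in $L$.

\begin{Lemma}\label{Lm: levels}
Let $L$ and $\eta$ be as in Claim {\rm B}, and let $\varphi\colon L\to\R$
be a Lipschitz function. Then the Lebesgue measure of $\varphi(L_k(\eta))$
tends to $0$.
\end{Lemma}

\begin{proof}
A Lipschitz map increases the capacity of a compact set by at most its
Lipschitz constant as a factor, and the measure of a compact subset of $\R$
is at most four times its capacity (\cite{Ran}, Theorems 5.3.1 and 5.3.2).
\end{proof}

\subsection{Proof of Theorem \ref{Thm: poles}}
Enlarging $E$, we may assume that it is connected and contains $\infty$ and
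all zeros of $cD$ in $\Omega$. Choose a smooth function
$\varphi\colon\PP\to[0,1]$ which equals $1$ on $E$ and has compact support
in $\Omega$. The set $L=\varphi^{-1}([1/3,2/3])$ is a compact subset of
$\Omega\setminus\{\infty\}$ on which $cD\ne0$. Hence $\alpha$ has no pole
in $L$, and there is $\eta>0$ such that for all $t\in L$ any two roots of
$F(t,\cdot)$ are at distance at least $2\eta$.

Let $k$ be large, and take $p=p_k$, $q=q_k$ and $R=R_k$. By Lemma
\ref{Lm: levels} and Sard's theorem, $\varphi$ has a regular value
$s\in[1/3,2/3]$ such that $\varphi^{-1}(s)$ meets neither $L_k(\eta)$ nor
the finite set of zeros of $F(t,R(t))$. Let $G$ be the component of
$\{\varphi>s\}$ which contains $E$. Its closure lies in $\Omega$, and it is
bounded by finitely many disjoint smooth Jordan curves contained in
$\varphi^{-1}(s)$. Since $p_k$ and $q_k$ are coprime, $q$ has no zero on
these curves. Thus $W=\PP\setminus G$ is admissible.

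On $\partial W$ we have $|\alpha-R|<\eta$, so every other root of $F$ is at
distance greater than $\eta$ from $R$. Along each component of
$\partial\widetilde W$ the function $\alpha\circ t$ coincides with one of
the roots, say $a_i$, and then $|y_i|>|y_j|$ for all $j\ne i$. By Lemma
\ref{Lm: twist of simplex}$(b)$, the number
$\tau(\Delta,\partial\widetilde W)$ is $N$ times the winding number of
$1/(\alpha-R)$ along $\partial W$. The latter is the winding number of
$\alpha-R$ along $\partial G$.

Write $\alpha-R=\rho/(cq)$, where $\rho=c\,(q\alpha-p)$ is holomorphic in
$G\setminus\{\infty\}$. The classical argument principle in $G$ gives
$$
\frac1N\,\tau(\Delta,\partial\widetilde W)
=\ord_\infty(\alpha-R)+Z(\rho,G)-Z(cq,G)\,.
$$
Since $Z(cq,G)+Z(cq,W)=\deg c+\deg q$, Proposition
\ref{Prp: main estimate} yields
$$
\ord_\infty(\alpha-R)+Z(\rho,G)\le\deg c+\deg q+\nu(W)-1\,.
$$
Finally, $\nu(W)\le\delta+\deg q-Z(q,G)$. Together with
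\eqref{eq: convergents}, this gives
$$
\deg b_{k+1}+Z(q,G)+Z(\rho,G)\le\delta+\deg c-1=\kappa\,.
$$
As $E\subset G$, the theorem follows.
\hfill$\square$

\begin{proof}[Proof of Corollary \ref{Crl: convergence}]
Pass to a subsequence along which the sets $\{q_k=0\}\cup\{\infty\}$
converge, in the Hausdorff metric on $\PP$, to a compact set $A^*$. Let
$A=(A^*\cap\Omega)\setminus\{\infty\}$. If $A$ contained $\kappa$ points,
then for large $k$ each of $\kappa$ small disjoint closed discs around them
would contain a zero of $q_k$. This contradicts Theorem \ref{Thm: poles},
so $\#A\le\kappa-1$.

Let $t_0\in\Omega\setminus(A\cup\{\infty\})$. Choose $r>0$ such that the
disc $|t-t_0|\le2r$ lies in $\Omega\setminus A^*$ and contains no pole of
$\alpha$ other than possibly $t_0$. For large $k$ the function $R_k$ is
holomorphic on this disc. Fix $\eta>0$ and apply Lemma \ref{Lm: levels} to
the function $|t-t_0|$ on the annulus $r\le|t-t_0|\le2r$. For all large $k$
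we obtain a circle in this annulus, centred at $t_0$, on which
$|\alpha-R_k|<\eta$.

If $\alpha$ had a pole of order $l$ at $t_0$, the integral of
$(t-t_0)^{l-1}(\alpha-R_k)$ over this circle would be a non-zero number
independent of $k$ and $\eta$, of absolute value at most $2\pi(2r)^l\eta$.
This is impossible for small $\eta$. So $\alpha-R_k$ is holomorphic in the
disc, and by the maximum principle $|\alpha-R_k|<\eta$ for $|t-t_0|\le r$.
\end{proof}

\section{Moving targets}\label{Sec: targets}

\noindent Here we apply Theorem \ref{Thm: argument principle} to a surface
without boundary.

For a meromorphic function $a$ on $X$, let $n_v(a)=\max\{0,-\ord_va\}$ be
the order of its pole at $v$. For $a\ne b$ put
$$
\lambda_v(a,b)=\ord_v(a-b)+n_v(a)+n_v(b)\,.
$$
This is the order of vanishing at $v$ of the chordal distance between $a$
and $b$. Hence it is non-negative, and it is positive exactly when
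$a(v)=b(v)$ in $\PP$. The triangle inequality and the fact that a principal
divisor has degree $0$ give
\begin{equation}\label{eq: lambda}
\lambda_v(a,b)\ge\min\{\lambda_v(a,f),\lambda_v(b,f)\}\,,\qquad
\sum_{v\in X}\lambda_v(a,b)=\deg a+\deg b\,.
\end{equation}

\begin{proof}[Proof of Theorem \ref{Thm: moving targets}]
After composing all the maps with one automorphism of $\PP$, we may assume
that none of them is identically $\infty$. Let $x_j=1/(a_j-f)$. From the
identity $x_i-x_j=(a_j-a_i)/((a_i-f)(a_j-f))$ we get
$$
\ord_v(x_i-x_j)
=2n_v(f)+\lambda_v(a_i,a_j)-\lambda_v(a_i,f)-\lambda_v(a_j,f)\,.
$$
For $v\notin S$ all these orders are equal to $2n_v(f)$. Therefore the
functions
$$
y_j=\frac{x_j-x_r}{x_1-x_r}\,,\qquad j=1,\dots,r-1\,,
$$
form a simplex $\Delta$ on $X\setminus S$. Put
$$
m_v=\max_{i\ne j}
\big(\lambda_v(a_i,f)+\lambda_v(a_j,f)-\lambda_v(a_i,a_j)\big)\,.
$$
Then $-\ord_v\Delta=m_v-2n_v(f)+\ord_v(x_1-x_r)$ for every $v\in X$, and
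this number vanishes outside $S$. Summing over $v$ and using Theorem
\ref{Thm: argument principle}, we obtain
\begin{equation}\label{eq: sum of mv}
\sum_{v\in X}m_v-2\deg f\le\max\{0,\,2g-2+\#S\}\,.
\end{equation}

Fix $v$, and number the $a_j$ so that $\lambda_v(a_1,f)$ is the largest of
the $\lambda_v(a_j,f)$. By the definition of $m_v$,
$$
\lambda_v(a_1,f)+\lambda_v(a_2,f)\le m_v+\lambda_v(a_1,a_2)\,.
$$
By \eqref{eq: lambda}, $\lambda_v(a_j,f)\le\lambda_v(a_1,a_j)$ for $j\ge3$.
Adding these inequalities gives an estimate which does not depend on the
numbering:
$$
\sum_{j=1}^r\lambda_v(a_j,f)\le m_v+\sum_{i<j}\lambda_v(a_i,a_j)\,.
$$
Let $H=\sum_j\deg a_j$. Summation over $v$ yields
$$
r\deg f+H\le\sum_{v\in X}m_v+(r-1)H\,,
$$
and the theorem follows from \eqref{eq: sum of mv}.
\end{proof}

\noindent We deduce Roth's theorem with $\varepsilon=0$ for several places
of an arbitrary complex function field.

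\begin{Corollary}
Let $f,a_1,\dots,a_r$, $r\ge3$, be distinct meromorphic functions on a
compact Riemann surface $X$ of genus $g$, and let $T\subset X$ be finite.
Then
$$
\sum_{v\in T}\sum_{j=1}^r\lambda_v(a_j,f)
\le2\deg f+2g+\#T+(2r-2)\sum_{j=1}^r\deg a_j\,.
$$
\end{Corollary}

\begin{proof}
Keep the notation $S$ and $H$, and let $M$ be the number of points at which
$f$ meets some $a_j$. By \eqref{eq: lambda}, $\#S\le M+(r-1)H$. So Theorem
\ref{Thm: moving targets} gives
$$
M\ge(r-2)\deg f-2g-(2r-3)H\,.
$$
The sum of $\sum_j\lambda_v(a_j,f)$ over all $v\in X$ equals $r\deg f+H$,
and the points outside $T$ contribute at least $M-\#T$ to it.
\end{proof}

\section{Algebraic points in families of curves}\label{Sec: families}

\noindent We deduce Theorem \ref{Thm: Vojta} from Theorem
\ref{Thm: moving targets} by the usual device of mapping the fibres to the
projective line (compare \cite{Yam,Gas}).

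\begin{proof}[Proof of Theorem \ref{Thm: Vojta}]
We write $O(d)$ for a quantity whose absolute value is at most $d$ times a
constant independent of $Y$ and $P$. An irreducible curve is
{\em horizontal} if it dominates $B$, and a divisor is {\em vertical} if it
has no horizontal component. A vertical divisor lies between $-\pi^*E$ and
$\pi^*E$ for some effective divisor $E$ on $B$. Hence its pull-back by $P$
has degree $O(d)$.

We may therefore discard the vertical components of $\cD$. We may also blow
up points of $\cX$, lift $P$, and replace $\cD$ by its strict transform.
Indeed, these operations change $K_{\cX}+\cD$ by vertical divisors and do
not enlarge $P^{-1}(\cD)$. Choose a rational function $\varphi$ on $\cX$
which is non-constant on the general fibre. After blowing up, we may assume
that
$$
\Phi=(\pi,\varphi)\colon\cX\to B\times\PP
$$
is a morphism.

Choose a reduced curve $\cA\subset B\times\PP$ with horizontal components,
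of degree $r\ge3$ over $B$, which contains $\Phi(\cD)$ and the images of
all horizontal components of the ramification divisor of $\Phi$. Let
$\cD+\cD'$ be the reduced sum of the horizontal components of
$\Phi^{-1}(\cA)$. A component with ramification index $e$ has coefficient
$e$ in $\Phi^*\cA$ and coefficient $e-1$ in the ramification divisor.
Thus $K_{\cX}+\cD+\cD'$ is linearly equivalent to
$\Phi^*(K_{B\times\PP}+\cA)$ plus a vertical divisor. In turn,
$K_{B\times\PP}+\cA$ is equivalent to $(r-2)(B\times\{\infty\})$ plus a
vertical divisor. Hence, with $f=\varphi\circ P$,
\begin{equation}\label{eq: comparison}
\deg P^*(K_{\cX}+\cD+\cD')=(r-2)\deg f+O(d)\,.
\end{equation}

Suppose first that $P(Y)\subset\cD'$. Then $P$ factors through the
normalization of one of finitely many horizontal curves, so
$\deg P^*(K_{\cX}+\cD)=O(d)$. As $2g-2\ge-2d$, the required inequality
holds. From now on $P(Y)\not\subset\cD'$.

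Fix a finite set $T\subset B$ with $\#T\ge2$ such that, over
$B\setminus T$, the curve $\cA$ is an unramified $r$-sheeted covering and
$\Phi^{-1}(\cA)=\cD\cup\cD'$. Fix a finite connected covering $B'\to B$,
unramified over $B\setminus T$, over which $\cA$ splits into the graphs of
maps $a_1,\dots,a_r\colon B'\to\PP$. Let $Y'$ be a component of the
normalization of $Y\times_BB'$, and let $e$ be its degree over $Y$. The
pull-back of $f$ to $Y'$ has degree $e\deg f$. The map $Y'\to B'$ has
degree at most $ed$, so the pull-backs of the $a_j$ have degrees
$e\cdot O(d)$.

Let
$$
S_Y=P^{-1}(\cD\cup\cD')\cup(\pi\circ P)^{-1}(T)\,,
$$
and let $S'$ be the preimage of $S_Y$ in $Y'$. Outside $S'$ the map
$Y'\to Y$ is unramified, and the pull-backs of $f,a_1,\dots,a_r$ take
pairwise distinct values. The genus $g'$ of $Y'$ therefore satisfies
$$
2g'-2+\#S'=e\,(2g-2+\#S_Y)\ge0\,.
$$
Applying Theorem \ref{Thm: moving targets} on $Y'$ and dividing by $e$, we
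obtain
$$
(r-2)\deg f\le2g-2+\#S_Y+O(d)\,.
$$
Finally, $\#S_Y\le\#P^{-1}(\cD)+\deg P^*\cD'+d\,\#T$. We substitute these
estimates into \eqref{eq: comparison} and subtract $\deg P^*\cD'$ from both
sides. This gives the inequality of the theorem.
\end{proof}

\end{document}
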